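\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ex}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Lag}{\mathcal L}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\di}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[The isoperimetric problem for the 120-cell]
{The isoperimetric problem for the 120-cell\\ and a moment theorem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 52B60; Secondary 52C17, 52A40, 94A34}
\keywords{Isoperimetric problem, regular polytopes, spherical caps, moment theorem, vector quantization}

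\begin{document}
\begin{abstract}
We show that, among convex polytopes in $\R^4$ with given volume and at most $120$ facets, the regular $120$-cell alone has the least surface area. This follows from a three-dimensional version of L.~Fejes T\'oth's moment theorem: for every radius, $120$ equal caps cover the largest part of $\Sp^3$ when they are centered at the vertices of the regular $600$-cell. The proof counts the centers by a sum of solid angles and reduces the estimate to inequalities for a single segment, triangle and tetrahedron.

The same argument gives a tetrahedral bound for the part of $\R^3$ covered by equal balls. In particular, it proves the lower bound for vector quantizers conjectured by Conway and Sloane in dimension three.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sp^3$ be the unit sphere in $\R^4$. We denote volume by $\vol$, surface area by $S$, and the cardinality of a set $A$ by $|A|$. We put $x_\pm=\max\{\pm x,0\}$. The aim of this article is to prove the following inequality.

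\begin{thm}\label{thm:iso}
Every convex four-dimensional polytope $P$ with at most $120$ facets satisfies
\[
 \frac{S(P)^4}{\vol(P)^3}\ge 15360\,(47\sqrt5-105).
\]
Equality holds only for the regular $120$-cell.
\end{thm}

The corresponding property of the regular dodecahedron goes back to Goldberg \cite{Gol} and L.~Fejes T\'oth \cite{FT48}. It follows from Fejes T\'oth's moment theorem \cite{FT72}, which compares the part of the plane or of $\Sp^2$ covered by equal discs with the part of a regular triangle covered by discs at its vertices. Fejes T\'oth went on to study extremal properties of the regular polytopes \cite{FT55,FT64}. To our knowledge, both the problem for $120$ facets and the three-dimensional moment theorem have remained open. We deduce the first from the second.

\begin{dfn}
Let $X$ be $\Sp^3$ or a flat three-dimensional torus. For a finite set $A\subset X$, let $u(A,r)$ be the proportion of $X$ at distance greater than $r$ from $A$. For a regular tetrahedron $\Delta$ in $\Sp^3$ or $\R^3$, let $u(\Delta,r)$ be the proportion of $\Delta$ at distance greater than $r$ from its vertices, and let $\alpha(\Delta)$ be the sum of its four solid angles divided by $4\pi$.
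\end{dfn}

\begin{thm}\label{thm:caps}
Let $X=\Sp^3$ and let $\Delta$ be a regular spherical tetrahedron of circumradius at most $\pi/8$, or let $X$ be a flat torus and $\Delta$ a regular Euclidean tetrahedron. If $A\subset X$ satisfies $|A|/\vol X\le\alpha(\Delta)/\vol\Delta$, then
\begin{equation}\label{eq:caps}
 u(A,r)\ge u(\Delta,r)\qquad\text{for every }r>0.
\end{equation}
If $r$ lies strictly between half the edge length and the circumradius of $\Delta$, then equality forces $A$ to be the vertex set of a regular $600$-cell in $\Sp^3$.
\end{thm}

The two ends of this range of radii correspond to packing and covering. In Euclidean space they give the bounds of Rogers \cite{Rog} and of Coxeter, Few and Rogers \cite{CFR}. The spherical packing bound is due to B\"or\"oczky \cite{Bor78}; for the covering question, see \cite{Bor04}. For intermediate radii, Bezdek and L\'angi \cite{BL} proved the Euclidean bound when no two centers are closer than the edge length of $\Delta$. Theorem~\ref{thm:caps} needs no separation. The optimality of the regular simplex was recently established for Gaussian maxima \cite{Mul} and for unions of caps \cite{Cap}; in $\Sp^3$ these results concern five points. The universal optimality of the $600$-cell \cite{CK} concerns sums over pairs of points, and the measure of a union of caps is not such a sum.

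We take our plan from Ivanov's solution of Zong's problem \cite{Iva}, which develops a proposal in \cite{DLMZ}. There, the boundary of the polar polytope is triangulated, and its vertices are counted by observing that the projected cones at each vertex $a$ partition $a^\perp$. A linear combination of this angle sum, the total measure and the quantity to be estimated is then bounded on each simplex, using integration by parts and affine dependence on one geometric parameter. Our quantity, the uncovered measure, naturally lives on the Voronoi cells. We therefore integrate by parts three times, passing from the cells to their facets, edges and vertices. The measures involved are those of Edelsbrunner's mixed complex \cite{Ede}. The weights that arise may be negative, as in the signed decomposition of \cite{EGMN}, and controlling them is the main difficulty.

To state the local result, let $\sigma$ be a Euclidean $k$-simplex. Write $R(\sigma)$ for its circumradius and $V(\sigma)$ for half the mean of its squared edge lengths; both are zero for a point. Let $\lambda_j$ be the barycentric coordinates of its circumcenter, and let $\sigma_j$ be the facet opposite the $j$th vertex. For a function $T(s,V)$, put
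\begin{align*}
 \D T(s,\sigma)&=T(s,V(\sigma))+\frac{2}{3-k}\bigl(s-R(\sigma)^2\bigr)\,\partial_sT(s,V(\sigma))&&(k\le2),\\
 \Sigma T(s,\sigma)&=\sum_j\lambda_j\,T(s,V(\sigma_j))&&(k\ge1).
\end{align*}
Given $K\ge0$ and numbers $s_0,\beta,\kappa$, define for $0<s<1/K$
\[
 c(s)=\sqrt{1-Ks},\qquad v(s)=\frac32\int_0^s\frac{\sqrt u}{c(u)}\di u,\qquad
 \Phi=\kappa-\beta v+\bigl(v-v(s_0)\bigr)_+ .
\]

\begin{thm}\label{thm:local}
Let $0\le K\le\frac43\sin^2\frac\pi8$ and $\frac12<s_0<\frac34$. There are $\beta\in(0,1)$, $\kappa\in(0,v(s_0))$ and functions $T_1,T_2$ such that
\begin{align}
 s^{-3/2}\Phi&\ge c\,\D T_1&&\text{for segments with }R^2\le s\ne\tfrac34,\label{eq:L1}\\
 \Sigma T_1&\ge c\,\D T_2&&\text{for triangles with }R^2\le s\ne\tfrac34,\label{eq:L2}\\
 \Sigma T_2&\ge0&&\text{for tetrahedra with }R^2=s.\label{eq:L3}
\end{align}
Both functions are locally Lipschitz in $s$, except that $T_1$ may jump downward at $s=\frac34$. All three inequalities are equalities for regular simplices of edge length $\sqrt2$ when $s\le\frac34$. The two sides of \eqref{eq:L1} are continuous in $(s,V)$ for $s\ne\frac34$, and they differ if $V\ne1$ or $s>\frac34$.
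\end{thm}

Section~\ref{sec:reduction} derives Theorem~\ref{thm:iso} from Theorem~\ref{thm:caps}, and Theorem~\ref{thm:caps} from Theorem~\ref{thm:local}. The functions $T_1$ and $T_2$ are constructed in Section~\ref{sec:local}. Section~\ref{sec:further} contains applications to mean width, coding and quantization, followed by the questions that remain.

\subsection*{Use of AI}
This article was written by an AI system. None of the proofs relies on a computer calculation.

\section{Proof of the isoperimetric theorem}\label{sec:reduction}

\subsection{Deduction of Theorem~\ref{thm:iso}}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $A$ be the set of outer unit normals of $P$, and let $P_A=\{x:a\cdot x\le1\text{ for }a\in A\}$. The mixed volume of $P,P,P,P_A$ equals $S(P)/4$. Minkowski's first inequality \cite[Theorem~7.2.1]{Sch} therefore gives Lindel\"of's bound
\[
 S(P)^4\ge256\vol(P)^3\vol(P_A),
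\]
with equality only if $P$ and $P_A$ are homothetic. In polar coordinates,
\begin{equation}\label{eq:polar}
 \vol(P_A)=\frac14\int_{\Sp^3}\frac{\di z}{\cos^4\dist(z,A)}
 =\frac{\pi^2}2+2\pi^2\int_0^{\pi/2}u(A,r)\frac{\sin r}{\cos^5r}\di r .
\end{equation}

The vertex set $A_*$ of the regular $600$-cell divides $\Sp^3$ into $600$ copies of the regular tetrahedron $\Delta$ of edge length $\pi/5$. The squared sine of its circumradius is $\frac34(1-\cos\frac\pi5)<0.144<\sin^2\frac\pi8$. Moreover, $\alpha(\Delta)/\vol\Delta=120/\vol\Sp^3$ and $u(A_*,r)=u(\Delta,r)$. By Theorem~\ref{thm:caps} and \eqref{eq:polar}, we have $\vol(P_A)\ge\vol(P_{A_*})$, with equality only if $A$ is congruent to $A_*$. Finally, $P_{A_*}$ is the regular $120$-cell of inradius one, whose volume is $60(47\sqrt5-105)$.
\end{proof}

\subsection{Proof of the tetrahedral bound}

We regard the sphere as a subset of $\R^4$. Rescale $X$ so that the Euclidean distances between the vertices of $\Delta$ equal $\sqrt2$, and let $K$ be the resulting curvature. To a distance $r$ we attach the number $s=K^{-1}\sin^2(\sqrt K\,r)$, read as $r^2$ if $K=0$. For $\sqrt K\,r<\pi/2$, we have $c(s)=\cos(\sqrt K\,r)$, and a ball of radius $r$ has volume $\frac{4\pi}3v(s)$. The circumradii of an edge of $\Delta$, a face of $\Delta$, and $\Delta$ itself correspond to $s=\frac12,\frac23,\frac34$. Thus, the assumption on $\Delta$ becomes $K\le\frac43\sin^2\frac\pi8$.

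Suppose for now that $A$ is in general position and that its covering radius is small: less than $\pi/(2\sqrt K)$ on the sphere, and less than half the injectivity radius on a torus. Its Delaunay subdivision is then a triangulation. We treat its simplices as flat; on the sphere they are the faces of the convex hull of $A$. A $k$-simplex $\sigma$ is dual to a Voronoi face $\sigma^*$ of dimension $3-k$. Let $s(z)$ be the number attached to $\dist(z,A)$, and put
\[
 I_k(\phi)=\binom3k^{-1}\sum_{\dim\sigma=k}\vol_k(\sigma)\int_{\sigma^*}\phi(s(z),\sigma)\di z .
\]

\begin{lem}\label{lem:transfer}
Let $k\le2$. If $T$ is Lipschitz in $s$, then $I_k(c\,\D T)=I_{k+1}(\Sigma T)$. If $T$ is Lipschitz apart from a downward jump, then $I_k(c\,\D T)\ge I_{k+1}(\Sigma T)$.
\end{lem}

\begin{proof}
Let $a$ be a vertex of $\sigma$. For $z\in\sigma^*$, let $Y(z)$ be the orthogonal projection of $z-a$ onto the tangent space of $\sigma^*$. On the sphere, $c=K\,a\cdot z$ and $Y=-\nabla c/K$. In the flat case, $Y$ is the vector from the circumcenter of $\sigma$ to $z$. In both cases,
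\[
 \operatorname{div}Y=(3-k)c,\qquad\nabla s=2cY,\qquad|Y|^2=s-R(\sigma)^2
\]
on $\sigma^*$. Hence, $\operatorname{div}(TY)=(3-k)\,c\,\D T$.

The facets of $\sigma^*$ are the faces $\tau^*$ for which $\sigma=\tau_j$ is a facet of $\tau$. The outer unit normal $n$ along $\tau^*$ is the inner unit normal of $\tau$ at $\sigma$. Let $o$ be the circumcenter of $\tau$. For $z\in\tau^*$, the vector $z-o$ is orthogonal to $\tau$, so
\[
 Y\cdot n=(o-a)\cdot n=\lambda_j\frac{(k+1)\vol_{k+1}(\tau)}{\vol_k(\sigma)} .
\]
Apply the divergence theorem, multiply by $\vol_k(\sigma)$, and sum over $\sigma$. Since $Y$ points in the direction of increasing $s$, a downward jump adds a nonpositive measure to $\operatorname{div}(TY)$.
\end{proof}

The number of centers enters through an angle sum. On the cell of $a$, the field $s^{-3/2}Y$ has zero divergence away from $a$. Its flux through a facet is the solid angle under which that facet is seen from $a$. The corresponding cones partition the tangent space at $a$. Summing over $a\in A$ gives
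\[
 I_1(s^{-3/2})=\frac{4\pi}3|A| .
\]
Next, $T_0=s^{-3/2}(\Phi-\kappa)$ satisfies $c\,\D T_0=\mathbf 1_{s>s_0}-\beta$ for $k=0$. If $s_0$ is attached to $r$, Lemma~\ref{lem:transfer} therefore yields
\begin{equation}\label{eq:lagrangian}
 \Lag(A):=\bigl(u(A,r)-\beta\bigr)\vol X+\frac{4\pi}3\kappa|A|=I_1(s^{-3/2}\Phi).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
If $r$ is at least the circumradius of $\Delta$, then $u(\Delta,r)=0$. If $r$ is at most half the edge length, the covered part of $\Delta$ consists of four non-overlapping sectors, and \eqref{eq:caps} is the union bound. We may thus assume that $\frac12<s_0<\frac34$ and take $\beta,\kappa,T_1,T_2$ from Theorem~\ref{thm:local}. If $X$ is a torus, we replace it by a finite cover of injectivity radius greater than $4r$.

We claim that $\Lag(A)\ge0$ for every finite set $A$. Adding a point at distance at least $2r$ from $A$ changes $\Lag$ by $\frac{4\pi}3(\kappa-v(s_0))<0$. Hence, we may assume that the covering radius is less than $2r$. By continuity, we may also assume general position. Then \eqref{eq:lagrangian}, Lemma~\ref{lem:transfer} and Theorem~\ref{thm:local} give
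\begin{equation}\label{eq:chain}
 \Lag(A)\ge I_1(c\,\D T_1)\ge I_2(\Sigma T_1)\ge I_2(c\,\D T_2)=I_3(\Sigma T_2)\ge0 .
\end{equation}

Now repeat the calculation inside $\Delta$, with its vertices as centers and with each $\sigma^*$ replaced by $\sigma^*\cap\Delta$. The new parts of the boundary lie in the facets of $\Delta$ that contain the vertices of $\sigma$. The field $Y$ is tangent to them, so they carry no flux. The solid angles add up to $4\pi\alpha(\Delta)$, and every step of \eqref{eq:chain} is an equality. Therefore,
\[
 \bigl(u(\Delta,r)-\beta\bigr)\vol\Delta+\frac{4\pi}3\kappa\,\alpha(\Delta)=0 .
\]
Since $\kappa>0$, comparison with $\Lag(A)\ge0$ proves \eqref{eq:caps}.

Suppose that equality holds. Then $\Lag(A)=0$, so the covering radius of $A$ is less than $2r$. If \eqref{eq:L1} were strict on an open part of a Voronoi facet of $A$, the first step of \eqref{eq:chain} would lose a fixed positive amount for all nearby sets in general position. This would give $\Lag(A)>0$. Hence, $V=1$ and $s\le\frac34$ on all Voronoi facets.

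A closest pair of centers shares a facet, so all Euclidean distances in $A$ are at least $\sqrt2$. By \eqref{eq:blichfeldt} below, any four centers nearest to a Voronoi vertex form a regular tetrahedron of edge length $\sqrt2$. There cannot be five such centers, as they would be equidistant points in a three-dimensional affine space. Thus, copies of $\Delta$ tile $X$ face to face. The dihedral angle of $\Delta$ lies between $70^\circ$ and $73^\circ$, so it equals $72^\circ$. The tiling is therefore that of the $600$-cell.
\end{proof}

\section{Proof of the local inequalities}\label{sec:local}

The proof of Theorem~\ref{thm:local} has three parts. We first deal with the signed weights $\lambda_j$ and reduce \eqref{eq:L2} to conditions on a few coefficients. For $s\le\frac34$, equality on regular simplices dictates these coefficients as averages of one explicit function. The second part proves that the averages have the required monotonicity. For $s>\frac34$ no equality is needed, and in the third part we continue $T_1$ and $T_2$ by rescaling.

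\subsection{From simplices to coefficients}

Let $\sigma$ have vertices $a_0,\dots,a_k$ and centroid $\bar a$. The sum of its squared edge lengths is $(k+1)\sum_i|a_i-\bar a|^2\le(k+1)^2R^2$. This is Blichfeldt's inequality
\begin{equation}\label{eq:blichfeldt}
 R^2\ge\frac k{k+1}V,
\end{equation}
valid for any $k+1$ points on a sphere of radius $R$. Also, $\sum_j\lambda_j|a_i-a_j|^2=2R^2$ for every $i$. Summing over $i$, we obtain for $k\ge2$
\begin{equation}\label{eq:facets}
 \sum_j\lambda_jV(\sigma_j)=\frac{k+1}{k-1}\Bigl(V-\frac2kR^2\Bigr).
\end{equation}
For a triangle, put $V_j=V(\sigma_j)$, $x_j=1-V_j$, $x=1-V$ and $y=R^2-\frac23$. Then
\begin{equation}\label{eq:xy}
 x_1+x_2+x_3=3x,\qquad y+\tfrac23x\ge0,\qquad\sum_j\lambda_jx_j=3x+3y .
\end{equation}

\begin{lem}\label{lem:triangle}
For every triangle and every nonnegative nondecreasing function $\psi$, we have $\sum_j\lambda_j\psi(x_j)\ge0$. If $x,y>0$, then $\sum_j\lambda_j(x_j)_+^2\ge3x^2$.
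\end{lem}

\begin{proof}
If the triangle is not obtuse, the weights are nonnegative, and the second claim follows from \eqref{eq:xy} by Jensen's inequality. Otherwise, let the angles be $\theta_1,\theta_2,\theta_3$ with $\theta_3>\pi/2$. Since $\theta_2<\pi-\theta_3$,
\[
 \lambda_1=\frac{1-\cot\theta_2\cot\theta_3}2\ge\frac1{2\sin^2\theta_3}=\frac{R^2}{V_3},
\]
and the same bound holds for $\lambda_2$. As $x_3\le x_1,x_2$, the identity
\[
 \sum_j\lambda_j\psi(x_j)=\psi(x_3)+\sum_{j=1,2}\lambda_j\bigl(\psi(x_j)-\psi(x_3)\bigr)
\]
proves the first claim. Now let $x,y>0$. If $V_3=1+e$ with $e\ge0$, then $x\le\frac23$ and
\[
 \sum_j\lambda_j(x_j)_+^2\ge\frac{(x_1+x_2)^2}{3(1+e)}=\frac{(3x+e)^2}{3(1+e)}\ge3x^2 .
\]
If $V_3<1$, all $x_j$ are positive and $\lambda_1,\lambda_2\ge\frac23$. Hence,
\[
 \sum_j\lambda_jx_j^2=\sum_{j=1,2}\lambda_j(x_j-x_3)^2+6x_3(x+y)-x_3^2
 \ge3(x-x_3)^2+6xx_3-x_3^2\ge3x^2 .\qedhere
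\]
\end{proof}

From now on, we write
\[
 \delta=s-\tfrac12,\qquad\varepsilon=s-\tfrac23 .
\]

\begin{cor}\label{cor:criterion}
Fix $s>0$. Let $G,H,p,p',q,q',Q$ be real numbers with
\begin{equation}\label{eq:pq}
 p+2\varepsilon p'=G,\qquad q+2\varepsilon q'=H+\tfrac43p',
\end{equation}
and put $E=2p'-3H$. Assume that $E,q',Q\ge0$. If $\varepsilon>0$, assume also that
\begin{equation}\label{eq:corner}
 (3H-q)x-\varepsilon E\le3Qx^2\qquad\text{for all }x\ge0 .
\end{equation}
Then every triangle with $R^2\le s$ satisfies
\[
 \sum_j\lambda_j\bigl(G-Hx_j+Q(x_j)_+^2\bigr)\ge p-qx+2(s-R^2)(p'-q'x).
\]
\end{cor}

\begin{proof}
By \eqref{eq:xy} and \eqref{eq:pq}, the difference of the two sides is
\[
 E\bigl(y+\tfrac23x\bigr)-2q'xy+Q\sum_j\lambda_j(x_j)_+^2 .
\]
Each term is nonnegative if $xy\le0$. Otherwise, \eqref{eq:xy} gives $x>0$ and $0<y\le\varepsilon$. Since $2\varepsilon q'=3H-q+\frac23E$, the first two terms add up to at least
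\[
 -\frac y\varepsilon\bigl((3H-q)x-\varepsilon E\bigr)\ge-3Qx^2 .
\]
Lemma~\ref{lem:triangle} completes the proof.
\end{proof}

\subsection{The choice of $\beta$ and $\kappa$}

Put $\mu=-c'/c=K/(2c^2)$. On $(0,\frac34]$, the bound on $K$ gives
\begin{equation}\label{eq:curv}
 Ks<0.15,\quad Ks(1-Ks)\le\tfrac18,\quad\mu<0.115,\quad\mu s<0.086,\quad0\le(\mu s)'<0.135 .
\end{equation}
Let $f=\mathbf 1_{s>s_0}-\beta$ and $F=\Phi/(cs^{3/2})$. Since $\Phi'=fv'$, we have for $s\ne s_0$
\begin{equation}\label{eq:ode}
 2sc^2F'=3f-(3-4Ks)F,\qquad2sc^2F''=4KF-(5-8Ks)F' .
\end{equation}
Define
\[
 g(s)=\int_0^1F(\tfrac12+t\delta)\di t,\qquad
 \eta(s)=\frac12\int_0^1(1-t)F'(\tfrac12+t\delta)\di t,\qquad G=\frac gc,\qquad H=\frac\eta c .
\]
These functions have locally Lipschitz derivatives, and
\begin{equation}\label{eq:geta}
 g=F(\tfrac12)+2\delta\eta,\qquad F=g+\delta g',\qquad G'=\frac{\mu F(\frac12)}c+(2\delta H)' .
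\end{equation}

Let $\av{\cdot}_s$ denote the integral over $t\in[0,1]$, with all functions evaluated at $s_t=\frac23+t^2\varepsilon$ unless an argument is shown. We write $\delta_t=s_t-\frac12$ and omit the subscript of the brackets when $s=\frac34$. Put
\[
 p(s)=\av{G}_s,\qquad q(s)=\av{H+\tfrac23(1-t^2)G'}_s .
\]
Every such average satisfies $\av\phi_s+2\varepsilon\frac{\di}{\di s}\av\phi_s=\phi(s)$. Together with $p'=\av{t^2G'}_s$, this shows that $p,q$ and their derivatives satisfy \eqref{eq:pq}. We require $p=0$ and $q=-\frac34p'$ at $s=\frac34$, that is,
\begin{equation}\label{eq:stationary}
 \av G=0,\qquad\av{H+s_tG'}=0 .
\end{equation}

To express this through $F$, put $\Ex\phi=\av{\phi/c}/\av{1/c}$ and $w(u)=\Ex(\delta_t^{-1}\mathbf 1_{s_t>u})$. The function $w$ is a nonincreasing probability density on $[\frac12,\frac34]$. Since $g(s)$ and $\eta(s)+sg'(s)$ are the means of $F(u)$ and $uF'(u)$ over $[\frac12,s]$, the conditions \eqref{eq:stationary} read
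\begin{equation}\label{eq:stationaryF}
 \int wF=\Ex g=0,\qquad\int w(u)\,uF'(u)\di u+\Ex(\mu s_tg)=0 .
\end{equation}

\begin{lem}\label{lem:shape}
There are $\beta\in(0,1)$ and $\kappa\in(0,v(s_0))$ satisfying \eqref{eq:stationary}. For these values, $F'<0$ on $(0,s_0)$ and $F'>0$ on $(s_0,\frac34]$. On both intervals,
\begin{equation}\label{eq:shape}
 2\le-\frac{sF''}{F'}\le\frac52 .
\end{equation}
\end{lem}

\begin{proof}
For each $\beta$, choose $\kappa$ so that $\int wF=0$. By \eqref{eq:ode}, $uF'=\frac32f/c^2+(\mu u-\frac32)F$. The left-hand side of the second condition in \eqref{eq:stationaryF} thus equals
\begin{equation}\label{eq:chi}
 \frac32\int\frac{wf}{c^2}+\int w\chi F,\qquad
 \chi(u)=\mu(u)u+\frac{\Ex(\mu s_t\delta_t^{-1}\mathbf 1_{s_t>u})}{w(u)} .
\end{equation}
The function $\chi$ is nondecreasing. Hence, $\int w\chi F\ge0$ whenever $F$ changes sign only once on $[\frac12,\frac34]$, from negative to positive. It follows that \eqref{eq:chi} is positive for $\beta=0$ and, in the same way, negative for $\beta=1$. Choose $\beta\in(0,1)$ for which it vanishes. Then $\Phi$ has its minimum at $s_0$, so $\Phi(s_0)<0$, that is, $\kappa<\beta v(s_0)$.

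Put $B=v/(cs^{3/2})$. From $v=3s^{3/2}\int_0^1t^2c(st^2)^{-1}\di t$, we see that $c^2B$ is nonincreasing and at most one, and that
\[
 v(\tfrac34)\le(\tfrac32)^{3/2}\,v(\tfrac12)/\cos\tfrac\pi8<2v(\tfrac12).
\]
We claim that $\kappa>\beta v(s_0)/2$. Otherwise, with $\theta=v(s_0)/v(\frac34)$, we have $\kappa<\beta\theta v$ on $[\frac12,\frac34]$, and so $F<(1-\theta)Bf$ there. Then $F$ changes sign once, from negative to positive, and $\int wBf>0$. Since $1/(c^2B)$ is nondecreasing, also $\int wf/c^2>0$. This makes \eqref{eq:chi} positive, a contradiction.

We now know that $\Phi>-\beta v/2$ on $(0,s_0]$ and $\Phi<(1-\beta)v/2$ on $[s_0,\frac34]$. Thus, wherever $F$ and $f$ have the same sign, $|F|\le B|f|/2$ and $(3-4Ks)|F|\le\frac32|f|$. By the first equation in \eqref{eq:ode}, $F'$ has the sign of $f$ in all cases, and $2sc^2|F'|\ge(3-4Ks)|F|$. With $e=Ks$, the second equation gives
\[
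 \Bigl|-\frac{sF''}{F'}-\frac52+\frac{3e}{2(1-e)}\Bigr|\le\frac{4e}{3-4e} .
\]
The upper bound in \eqref{eq:shape} follows from $e\le\frac14$, and the lower bound from $e(1-e)\le\frac18$.
\end{proof}

\subsection{Monotonicity of the averages}

The function $F$ is convex up to $s_0$, has a convex corner there, and is concave on $(s_0,\frac34]$. We first compare these two parts. Put
\[
 m_-=|F'(\tfrac12)|,\quad m_+=F'(s_0+),\quad\delta_0=s_0-\tfrac12,\quad J=F(\tfrac12)-F(s_0),\quad\Gamma=J+\delta_0m_+ .
\]
In integrals against the measure $\di F'$, we use the variable $\xi=u-\frac12$. Then $\Gamma=\int_{[0,\delta_0]}\xi\di F'$. Let $\psi$ equal $m_+$ on $[\frac12,s_0]$ and $F'$ on $(s_0,\frac34]$. This function is nonincreasing; denote its mean by $\bar\psi$.

\begin{lem}\label{lem:gamma}
We have $\frac47m_+\le\bar\psi\le\frac{16}3\Gamma$.
\end{lem}

\begin{proof}
By \eqref{eq:shape}, $\psi(u)\ge m_+(2u)^{-5/2}$. Jensen's inequality gives $\bar\psi\ge(\frac54)^{-5/2}m_+\ge\frac47m_+$.

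By Chebyshev's integral inequality,
\[
 w\le\av{1/\delta_t}=6\int_0^1\frac{\di t}{1+t^2/2}\le6\Bigl(1-\frac16+\frac1{20}\Bigr)=5.3 .
\]
On $[\frac23,\frac34]$ we have $g'\ge-J/\delta\ge-6J$. Since $\Ex g=0$, the term $\Ex(\mu s_tg)$ is a covariance, and \eqref{eq:curv} bounds it below by $-\frac12\cdot0.135\cdot6J/144\ge-0.003J$. Hence, \eqref{eq:stationaryF} gives
\[
 s_0\int_{s_0}^{3/4}wF'\le(5.3\,s_0+0.003)J .
\]
Both $w$ and $\psi$ are nonincreasing, so $\bar\psi\le\int w\psi\le5.3\,\delta_0m_++5.306J\le\frac{16}3\Gamma$.
\end{proof}

\begin{lem}\label{lem:H}
On $(0,\frac34]$, we have $\eta'>0$ and $H'>0$. On $(0,\frac12]$, we also have $\eta'\ge\frac43|\eta|$.
\end{lem}

\begin{proof}
Note that $cH'=\eta'+\mu\eta$. For $s\le\frac12$,
\begin{equation}\label{eq:etaprime}
 \eta'=\frac12\int_0^1t(1-t)F''(\tfrac12+t\delta)\di t .
\end{equation}
Here $F''\ge4|F'|$, and $|F'(\frac12+t\delta)|$ is nondecreasing in $t$. Chebyshev's inequality with weight $1-t$ gives $\eta'\ge\frac43|\eta|>0$.

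For $s>\frac12$, the same formula reads $2\delta^3\eta'=\int_{[0,\delta]}\xi(\delta-\xi)\di F'$. Put $\ell=\min\{\delta,\delta_0\}$, and let $\Pi>0$ be the contribution of $[0,\ell]$. By \eqref{eq:shape},
\begin{equation}\label{eq:left}
 0.36\,m_-\le|F'|\le m_-\quad\text{and}\quad F''\ge\tfrac83\cdot0.36\,m_-\qquad\text{on }[\tfrac12,s_0).
\end{equation}
In particular, the jump of $F'$ at $s_0$ is at least $0.36\,m_-$. Therefore,
\[
 \Pi\ge0.36\,m_-\ell\bigl(\tfrac49\delta\ell+\delta-\ell\bigr)
 \ge0.32\,m_-\ell\delta\bigl(\delta-\tfrac\ell2\bigr)\ge0.32\cdot2\delta^3\eta_- ,
\]
where the last step uses $2\delta^2\eta=\int_0^\delta(\delta-\xi)F'\di\xi$.

If $z=\delta-\delta_0>0$, then also $\Pi\ge z\Gamma$. On $(\delta_0,\delta]$ we have $|F''|\le5m_+$. As $\delta_0\le\frac14-z$, Lemma~\ref{lem:gamma} bounds the negative contribution by
\[
 5m_+z^2\Bigl(\frac{\delta_0}2+\frac z6\Bigr)\le\frac{15}{256}m_+z\le0.55\,z\Gamma\le0.55\,\Pi .
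\]
In either case, $\eta'>0$ and $\eta'\ge0.144\,\eta_-$. Since $\mu<0.115$, this gives $H'>0$.
\end{proof}

Put $b=-H(\frac23)$ and $\Lambda=H+b$. Then $\Lambda$ is nonnegative and increasing on $[\frac23,\frac34]$.

\begin{lem}\label{lem:b}
For $\frac23\le s\le\frac34$, we have $b\ge\av\Lambda_s+\frac{81}{86}\Lambda(s)$. Moreover, $F(\frac12)>0$, and hence $G'\ge(2\delta H)'$.
\end{lem}

\begin{proof}
By \eqref{eq:geta}, the first condition in \eqref{eq:stationary} says that $F(\frac12)\av{1/c}=-2\av{\delta_tH}$. The second then becomes
\[
 \av{WH}+\av{2s_t\delta_tH'}=0,\qquad W=1+2s_t-2\,\Ex(\mu s_t)\,\delta_t .
\]
The weight $W$ is positive and increasing, and $\av W\le\frac{43}{18}$. Also, $\di s_t=\frac t6\di t$, and
\[
 \frac{12s_t\delta_t}t=\frac{(8+t^2)(2+t^2)}{12t}\ge\frac94\qquad\text{for }0<t\le1 .
\]
Hence, $b\av W\ge\av W\av\Lambda+\frac94\Lambda(\frac34)$. This proves the first claim for $s=\frac34$, and monotonicity gives it for smaller $s$. In particular, $b\ge1.9\av\Lambda>0$. Thus, $\av{\delta_tH}\le\frac14\av\Lambda-\frac16b<0$, and so $F(\frac12)>0$.
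\end{proof}

\begin{lem}\label{lem:second}
We have $H'+\frac34G''\ge0$ on $(0,\frac34]\setminus\{s_0\}$. Consequently, $q'\ge0$ and $p''+\frac43q'\ge0$ on $(0,\frac34]$.
\end{lem}

\begin{proof}
Since $\mu'=2\mu^2$,
\[
 c\bigl(H'+\tfrac34G''\bigr)=\eta'+\tfrac34g''+\mu\eta+\tfrac32\mu g'+\tfrac94\mu^2g .
\]
For $s\le\frac12$, we have $g,g''\ge0$ and $g'=2\eta+2\delta\eta'\ge2\eta-\eta'$. The expression is then at least $(1-\frac32\mu)\eta'-4\mu|\eta|$, which is positive by Lemma~\ref{lem:H}.

For $s>\frac12$, we have $g'\ge2\eta$ and $g\ge-\eta_-/2$, so the last three terms add up to at least $-0.48\,\eta_-$. It suffices to show that $\eta'+\frac34g''\ge\frac23\eta_-$. We use the formula
\[
 \delta^2\bigl(\eta'+\tfrac34g''\bigr)=\int_{[0,\delta]}\frac\xi2\Bigl(1+\frac\xi{2\delta}\Bigr)\di F' .
\]
If $s<s_0$, then \eqref{eq:left} gives $\eta'+\frac34g''\ge0.32\,m_-\ge|\eta|$.

If $s>s_0$, the interval $[0,\delta_0]$ contributes at least $\Gamma/2$. On $(\delta_0,\delta]$, we have
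\[
 |F''|\le\frac{5\psi}{1+2\xi},\qquad\frac{1+\xi/(2\delta)}{1+2\xi}\le\frac{3}{2(1+2\delta)}\le\frac1{4\delta} .
\]
The negative contribution is therefore at most
\[
 \frac5{8\delta}\int_0^\delta\xi\psi\di\xi\le\frac5{16}\int_0^\delta\psi\di\xi\le\frac5{64}\bar\psi\le\frac5{12}\Gamma .
\]
Since $\Gamma\ge J\ge2\delta\eta_-$, we get $\eta'+\frac34g''\ge\eta_-/(6\delta)\ge\frac23\eta_-$.

Together with Lemma~\ref{lem:H}, this gives $H'+\theta G''\ge0$ for all $\theta\in[0,\frac34]$. The remaining claims follow from
\begin{equation}\label{eq:qprime}
 q'=\av{t^2\bigl(H'+\tfrac23(1-t^2)G''\bigr)}_s,\qquad p''=\av{t^4G''}_s .
\end{equation}
If $s=s_0=\frac23$, these derivatives are understood as one-sided.
\end{proof}

\subsection{The range $s\le\frac34$}

Put $Q(s)=0$ for $s\le\frac23$, and $Q(s)=\Lambda(s)-\av\Lambda_s$ for $\frac23<s\le\frac34$.

\begin{lem}\label{lem:inner}
The assumptions of Corollary~\ref{cor:criterion} hold for every $s\in(0,\frac34]$. For $s>\frac23$,
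\begin{equation}\label{eq:Qbounds}
 H\le\tfrac5{86}Q,\qquad\varepsilon E\ge0.325\,Q,\qquad3H-q\le1.96\,Q .
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:b}, $2p'\ge2\frac{\di}{\di s}\av{2\delta_tH}_s=(2\delta H(s)-\av{2\delta_tH}_s)/\varepsilon$. Since $\delta-\av{\delta_t}_s=\frac23\varepsilon$, this gives
\begin{equation}\label{eq:E}
 E\ge-\frac53H(s)+\frac2\varepsilon\av{\delta_t\bigl(H(s)-H(s_t)\bigr)}_s .
\end{equation}
If $s<\frac23$, then $H(s)\le H(s_t)<0$ and $\delta_t\ge-t^2|\varepsilon|$. The last term is at least $-\frac23|H(s)|$, so $E\ge0$. The case $s=\frac23$ follows by continuity.

Let $s>\frac23$. Lemma~\ref{lem:b} gives $H\le\frac5{86}\Lambda-\av\Lambda_s\le\frac5{86}Q$. Since $\delta_t\ge\frac16$ and $\varepsilon\le\frac1{12}$, the estimate \eqref{eq:E} yields $\varepsilon E\ge(\frac13-\frac5{36}\cdot\frac5{86})Q\ge0.325\,Q$. Next, $G'\ge2H\ge-2b$ on $[\frac23,\frac34]$, so $q\ge\av\Lambda_s-\frac{17}9b$. Therefore,
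\[
 3H-q\le3\Lambda-\tfrac{10}9b-\av\Lambda_s\le\tfrac{84}{43}\Lambda-\tfrac{19}9\av\Lambda_s\le1.96\,Q .
\]
Finally, \eqref{eq:corner} holds because $1.96^2<12\cdot0.325$.
\end{proof}

For $s\le\frac34$, with $x=1-V$, define
\begin{equation}\label{eq:Tinner}
 T_1=g-\eta x+\tfrac9{10}\phi,\qquad\phi=x_+^2\,\frac{\eta(s)-\eta(V/2)}{2s-V},\qquad T_2=p-qx .
\end{equation}
The function $T_1$ is needed only for $0<V\le2s$, and $\phi$ extends to $V=2s$ by continuity. From \eqref{eq:geta}, we obtain on segments
\begin{equation}\label{eq:DT1}
 \D(g-\eta x)=F-\tfrac12\eta'x^2,\qquad\D\phi=\tfrac12\eta'x_+^2 .
\end{equation}

\begin{lem}\label{lem:phi}
For fixed $s\le\frac34$, the function $\frac9{10}\phi/c-Qx_+^2$ is nonnegative and nondecreasing in $x$.
\end{lem}

\begin{proof}
We may assume that $0\le x<1$. By \eqref{eq:DT1}, $g-\eta x+\phi$ is the mean of $F$ between $V/2$ and $s$. If $s\le\frac12$, this mean is a convex function of $V\in(0,1]$ with tangent $g-\eta x$ at $V=1$, which proves the claim.

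If $s>\frac12$, write $\phi/c=\zeta N$, where
\[
 \zeta(x)=\frac{x^2}{2\delta+x},\qquad N(x)=\frac{\eta(s)-\eta(\frac{1-x}2)}{c(s)} .
\]
Both factors are nonnegative and increasing. This settles the case $s\le\frac23$.

Let $s>\frac23$. We have $m_-/(4c(s))\ge-H(\frac12)\ge b\ge0.9\Lambda$, and in particular $N(0)\ge\Lambda$. By \eqref{eq:shape},
\[
 F''\bigl(\tfrac{1-tx}2\bigr)\ge4m_-(1-tx)^{-3}\ge4m_-(1+3tx).
\]
Now \eqref{eq:etaprime} gives $N'\ge0.9\Lambda(\frac23+x)$, and so $N\ge\Lambda(1+0.6x+0.45x^2)$. Since $\delta\le\frac14$, we also have $\zeta\ge2x^2/(1+2x)$ and $\zeta'\ge\frac83x/(1+2x)$. Hence,
\[
 \tfrac9{10}(\zeta N)'\ge2\Lambda x\,\frac{1.2+1.26x+1.35x^2}{1+2x}\ge2\Lambda x\ge2Qx .\qedhere
\]
\end{proof}

\subsection{The range $s>\frac34$}

Let $G_0,h_0,Q_0,c_0$ be the values of $G,-H,Q,c$ at $s=\frac34$. At this point, \eqref{eq:pq} and \eqref{eq:stationary} give
\begin{equation}\label{eq:end}
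 p=0,\quad p'=6G_0,\quad q=-\tfrac92G_0,\quad q'=75G_0-6h_0,\quad\varepsilon E=G_0+\tfrac14h_0 .
\end{equation}

\begin{lem}\label{lem:end}
We have $G_0>0$ and $-\frac15G_0\le h_0\le12G_0$. Moreover,
\[
 s^{-3/2}\Phi(s)\ge c_0^2\bigl(1.3\,G_0+\tfrac13h_0\bigr)\qquad\text{for }s\ge\tfrac34 .
\]
\end{lem}

\begin{proof}
If $h_0\le0$, then \eqref{eq:Qbounds} gives $G_0\ge0.325\,Q_0>0$ and $-h_0\le\frac5{86}Q_0\le\frac15G_0$.

If $h_0>0$, then $q'\ge0$ gives $G_0>0$. By \eqref{eq:geta}, $F(\frac12)/c_0=G_0+\frac12h_0$, and on $[\frac23,\frac34]$
\[
 G'\le0.115\bigl(G_0+\tfrac12h_0\bigr)-2h_0+\tfrac12H' .
\]
Since $\av{t^2G'}=6G_0$, it follows that $\av{t^2H'}\ge11.9\,G_0+1.29\,h_0$. On the other hand, $G''\ge-\frac43H'$ and \eqref{eq:qprime} give $\av{t^2H'}\le9q'=675G_0-54h_0$. Thus, $h_0\le12G_0$.

At $s=\frac34$, Lemma~\ref{lem:second} yields $G'=3p'+\frac16p''\ge3p'-\frac29q'=\frac43(G_0+h_0)$. Therefore,
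\[
 F(\tfrac34)/c_0=G_0+\tfrac14(G'-\mu G_0)\ge1.3\,G_0+\tfrac13h_0 .
\]
This is the last claim for $s=\frac34$. For $s>s_0$, the function $s^{-3/2}\Phi=(1-\beta)s^{-3/2}v-(v(s_0)-\kappa)s^{-3/2}$ is increasing.
\end{proof}

For $s>\frac34$, write $s=\frac34e^\tau$ and $x=1-Ve^{-\tau}$. Put
\[
 \gamma_0=\tfrac{23}2-h_0/G_0\in[-0.5,11.7],\qquad\omega=\max\{\gamma_0,4\}.
\]
In this range, we give the letters $G$, $h$, $Q$ a new meaning as functions of $\tau\ge0$:
\[
 h=h_0e^{-\omega\tau},\qquad\frac{\di G}{\di\tau}=h-\tfrac{23}2G,\quad G(0)=G_0,\qquad
 Q=\begin{cases}Q_0e^{-\omega\tau},&\gamma_0>10,\\0,&\gamma_0\le10.\end{cases}
\]
Let $\gamma=\frac{23}2-h/G$, so that $\di G/\di\tau=-\gamma G$. If $\gamma_0\ge4$, then $G=G_0e^{-\omega\tau}$ and $\gamma=\gamma_0$. If $\gamma_0<4$, then $G/h$ increases toward $\frac2{15}$, so $G>0$ and $\gamma_0\le\gamma<4$. Define
\begin{equation}\label{eq:Touter}
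 T_1=cU,\qquad U=G+hx+Qx_+^2,\qquad T_2=\tfrac92Gx .
\end{equation}

\begin{lem}\label{lem:outer}
For $s>\frac34$ and $0<V\le2s$, we have $c\,\D T_1\le c_0^2(1.25\,G_0+\frac13h_0)$.
\end{lem}

\begin{proof}
Here $-\frac12\le x<1$. Put $\rho=1-V/(2s)=(1+2x)/3$. Differentiation at fixed $V$ gives $\D U=U+\rho\,\partial_\tau U=G+\frac13h+Z$, where
\[
 Z=-\gamma G\rho+hx\bigl(\tfrac53-(\omega+1)\rho\bigr)+Q\bigl(x_+^2(1-\omega\rho)+2\rho x_+(1-x)\bigr).
\]
We show that $Z\le G/5$.

If $\gamma_0<4$, then $Z=-\gamma G\rho-\frac{10}3hx^2$. This is nonpositive when $\gamma\ge0$. When $\gamma<0$, we have $h\ge11.5\,G$, and so $Z\le G(\frac16+\frac x3-38x^2)\le G/5$.

Let $\gamma_0\ge4$ and $x<0$. If $h<0$, then $Z\le\frac53|hx|\le G/6$. If $h\ge0$, then $\rho\le\frac13$ and $|x|\le\frac12$ give
\[
 Z\le\tfrac12\rho G\bigl((\gamma-4)(\tfrac{23}2-\gamma)-2\gamma\bigr)\le0 .
\]

Let $\gamma_0\ge4$ and $x\ge0$, so that $\rho\ge\frac13$. The first two terms of $Z$ add up to at most $-\gamma G\rho$ if $h\ge0$, and to at most $-9G\rho$ if $h<0$. The third term is present only for $\gamma>10$. In that case, \eqref{eq:Qbounds} and \eqref{eq:end} give $Q\le4.3\,G$, and the term is at most $\rho Q/2$. Hence, $Z\le0$.

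Thus, $\D U\le\frac65G+\frac13h$. This bound is positive and decreases with $\tau$: it is a multiple of $e^{-\omega\tau}$ if $\gamma_0\ge4$, and otherwise its derivative is $-\frac65\gamma G-\frac43h<0$. Also, $-\rho U\le h_+/24$ and $sh_+\le\frac34\cdot12G_0$. By \eqref{eq:curv},
\[
 c\,\D T_1=c^2\D U-\tfrac12Ks\rho U\le c_0^2\bigl(\tfrac65G_0+\tfrac13h_0+0.043\,G_0\bigr).\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $\beta,\kappa$ from Lemma~\ref{lem:shape}, and define $T_1,T_2$ by \eqref{eq:Tinner} and \eqref{eq:Touter}. At $s=\frac34$, the function $T_2$ is continuous by \eqref{eq:end}, and $T_1$ can only jump downward by Lemma~\ref{lem:phi}.

For $s<\frac34$, the identities \eqref{eq:DT1} give
\[
 s^{-3/2}\Phi-c\,\D T_1=\tfrac12c\,\eta'\bigl(x^2-\tfrac9{10}x_+^2\bigr).
\]
By Lemma~\ref{lem:H}, this is positive unless $V=1$, where it vanishes. For $s>\frac34$, Lemmas~\ref{lem:end} and~\ref{lem:outer} give strict inequality. This proves the assertions about \eqref{eq:L1}.

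For $s<\frac34$, Lemmas~\ref{lem:triangle} and~\ref{lem:phi} show that $\Sigma T_1\ge c\sum_j\lambda_j(G-Hx_j+Q(x_j)_+^2)$. Now \eqref{eq:L2} follows from Corollary~\ref{cor:criterion} and Lemma~\ref{lem:inner}. For the regular triangle of edge length $\sqrt2$, both sides equal $g(s)$.

For $s>\frac34$, scale the triangle by $e^{-\tau/2}$. Then \eqref{eq:L2} becomes the conclusion of Corollary~\ref{cor:criterion} at $s=\frac34$, with $H=-h$ and with the coefficients \eqref{eq:end} formed from $G,h$ in place of $G_0,h_0$. Since $-G/5\le h\le12G$, we have $E,q'\ge0$. If $\gamma_0\le10$, then $3H-q=3(\gamma-10)G\le0$, so \eqref{eq:corner} holds. If $\gamma_0>10$, all coefficients are $e^{-\omega\tau}$ times those of Lemma~\ref{lem:inner} at $s=\frac34$, and \eqref{eq:corner} holds again.

Finally, consider a tetrahedron with $R^2=s$. Since $T_2$ is affine in $V$, \eqref{eq:facets} and \eqref{eq:blichfeldt} give
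\[
 \Sigma T_2=T_2(s,V'),\qquad V'=2V-\tfrac43s\le\tfrac43s .
\]
For $s>\frac34$, this is nonnegative by \eqref{eq:Touter}. For $s\le\frac34$, we have $q(s)\le q(\frac34)<0$. Hence, by \eqref{eq:end} and Lemma~\ref{lem:second},
\[
 \Sigma T_2\ge p(s)+\tfrac43\bigl(s-\tfrac34\bigr)q(s)
 =\int_s^{3/4}\Bigl((u-s)p''(u)+\tfrac43\bigl(\tfrac34-s\bigr)q'(u)\Bigr)\di u\ge0 .
\]
This proves \eqref{eq:L3}. For the regular tetrahedron of edge length $\sqrt2$, we have $\Sigma T_2=p(\frac34)=0$.
\end{proof}

\section{Consequences and open problems}\label{sec:further}

\subsection{Moments, codes and quantizers}

Integration of \eqref{eq:caps} in $r$ gives the usual form of the moment theorem.

\begin{cor}[The moment theorem]\label{cor:moment}
Let $X,\Delta,A$ be as in Theorem~\ref{thm:caps}, and let $\phi$ be nondecreasing. The mean of $\phi(\dist(z,A))$ over $X$ is at least the mean over $\Delta$ of $\phi$ evaluated at the distance to the nearest vertex.
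\end{cor}

Every increasing function of $\max_{a\in A}a\cdot z$ is a decreasing function of $\dist(z,A)$ on $\Sp^3$. Integrating over spheres centered at the origin, as in \cite{BKT}, we obtain two further extremal properties.

\begin{cor}
Among sets of $120$ points on $\Sp^3$, the vertex set of the regular $600$-cell has the convex hull of largest mean width. As a set of equiprobable signals in white Gaussian noise, it minimizes the error probability of maximum likelihood decoding at every noise level.
\end{cor}

Conway and Sloane \cite{CS} conjectured a lower bound for the normalized mean squared error of vector quantizers, computed from the regular simplex. Its three-dimensional case is the next statement.

\begin{cor}[The Conway--Sloane bound]\label{cor:CS}
Every set $A$ of $N$ points in $[0,1]^3$ satisfies
\[
 \frac{N^{2/3}}3\int_{[0,1]^3}\dist(z,A)^2\di z\ge\frac{43}{360}\Bigl(\frac9\pi\arccos\frac13-3\Bigr)^{2/3}\approx0.077875 .
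\]
\end{cor}

\begin{proof}
Reflection in the faces of the cube gives at most $8N$ points on $\R^3/(2\mathbb Z)^3$ with the same mean squared distance. A regular tetrahedron has $\alpha=\frac3\pi\arccos\frac13-1$. If its edge length is $\sqrt2$, its volume is $\frac13$, and the squared distance to the nearest vertex is $1-2\max_it_i+\sum_it_i^2$ in barycentric coordinates. This has mean $1-\frac{25}{24}+\frac25=\frac{43}{120}$. Scale the tetrahedron by $(3\alpha/N)^{1/3}$ and apply Corollary~\ref{cor:moment}.
\end{proof}

For comparison, Zador's bound \cite{Zad}, which replaces each cell by a ball, is $0.076967$. The body-centered cubic lattice attains $0.078543$ and is optimal among lattices \cite{BS}. The recent improvement of Zador's bound in \cite{Liu} is also restricted to lattices.

\subsection{Open problems}

Theorem~\ref{thm:caps} gives the tetrahedral bound for every number $N\ge120$ of caps. We have not proved it for tetrahedra of circumradius greater than $\pi/8$, or in hyperbolic space. The restriction on the curvature is used throughout the one-variable estimates of Section~\ref{sec:local}.

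Lemma~\ref{lem:transfer} and the identity \eqref{eq:facets} extend to every dimension. Our control of the negative weights, however, rests on Lemma~\ref{lem:triangle}, which is special to triangles. It is natural to ask for an analogue of this lemma for simplices that would carry the moment theorem to higher dimensions.

\end{document}
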